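\documentclass[12pt,a4paper]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{assumption}[definition]{Assumption}
\newtheorem{notation}[definition]{Notation}

\title{A Sharp Integral Test for Limiting Directions and the Dirichlet Problem at Infinity on Manifolds of Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine how fast the curvature of a complete, simply connected manifold with sectional curvature at most $-1$ may fall to $-\infty$ before Brownian motion can lose its limiting direction. If the volume $V(r)$ of the ball of radius $r$ satisfies $\int^\infty e^{-r}\log\log V(r)\,dr<\infty$, then the manifold is convex at infinity, Brownian motion and elliptic zero-drift Markov chains converge to the sphere at infinity, and the Dirichlet problem at infinity is solvable. In particular, a lower curvature bound $-e^{\Phi(r)}$ suffices when $\int^\infty e^{-r}\Phi(r)\,dr<\infty$. This allows doubly exponential growth of the curvature, whereas earlier results required growth slower than $e^{2r}$. We show by examples that both integral tests are exact in every dimension at least three.
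\end{abstract}

\section{Introduction}

On a complete, simply connected manifold whose sectional curvature $K$ lies between two negative constants, Brownian motion escapes to infinity in a definite direction \cite{prat}, and every continuous function on the sphere at infinity is the boundary value of a harmonic function \cite{anderson,sullivan}. In this paper we ask how much of the lower curvature bound is needed. Alongside Brownian motion we treat discrete-time Markov chains with zero drift. Armstrong and King \cite{ak} showed that such chains can be recurrent in negative curvature, but that the uniformly elliptic ones are transient whenever $K\le -1$, with no lower bound at all. Our concern is the question that follows transience, namely whether the process has a limiting direction.

For Brownian motion on a surface the upper bound is again enough \cite{kendall}. In dimension three it is not: Ancona \cite{ancona} and Borb\'ely \cite{borbely98} constructed manifolds with $K\le-1$ on which the Dirichlet problem at infinity cannot be solved. Write $r$ for the distance from a fixed point. Under $K\le -1$, solvability was proved by Borb\'ely \cite{borbely92} for $K\ge -e^{\lambda r}$ with $\lambda<1/3$, and by Hsu \cite{hsu} for $\Ric\ge -h(r)^2e^{2r}$ with $h$ nonincreasing and $\int^\infty rh(r)\,dr<\infty$; see also Ji \cite{ji}. Ripoll and Telichevesky \cite{rt} proved convexity at infinity, which also serves for nonlinear equations, for $K\ge -r^{-2-\eta}e^{2r}$ with $\eta>0$. All these results stop short of $e^{2r}$. By contrast, Holopainen's estimate for the curvature in Borb\'ely's counterexample is $-\exp(\frac12e^{2r})$. This gap is pointed out by Casteras, Holopainen and Ripoll \cite{chr}, who reach faster rates when the upper bound also tends to $-\infty$. Arnaudon, Thalmaier and Ulsamer \cite{atu} discuss the role of the lower bound as an open problem, in connection with the conjecture of Greene and Wu \cite{gwbook} on bounded harmonic functions.

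We close the gap with an exact integral test. For example, in dimension at least three the bound
\[ -\exp\left(e^{r}/r^{q}\right)\le K\le -1 \qquad (\text{lower bound for large } r) \]
guarantees a limiting direction, convexity at infinity and solvability of the Dirichlet problem if $q>1$, and guarantees none of them if $q\le1$. The positive half needs only a bound on the volume of balls, which may grow at a triply exponential rate.

The earlier constructions of barriers and convex sets smooth an angular function at the curvature scale, and so pay a power of the curvature at each radius. We use instead a soft minimum of the distances to $N$ points on a much smaller sphere. Seen from far away, these points lie in almost the same direction. As a result the exponential of the soft minimum is convex at distance $\frac12\log\log N+O(1)$ from the sphere and beyond, however negative the curvature is there.

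Three other ingredients come from earlier work. Summing angular losses over successive spheres goes back to Anderson \cite{anderson}. Using the distance to a convex set as a barrier goes back to Choi \cite{choi}. Our examples, like those of Ancona and Borb\'ely, are warped products in which the warping function produces a sideways drift.

Section \ref{sec:model} sets out the model and states the results. Section \ref{sec:geom} proves the estimate for convex hulls on which the test rests, and Section \ref{sec:limits} deduces the behaviour of Brownian motion and of Markov chains. Section \ref{sec:decay} applies the method to curvature that decays quadratically. Section \ref{sec:examples} constructs the examples. Two technical arguments are deferred to the appendix.

\section{Model and Main Results}
\label{sec:model}

Throughout, $M$ is a smooth, complete, simply connected Riemannian manifold of dimension $d\ge2$ and nonpositive sectional curvature $K$, with a chosen origin $O$.

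\begin{notation}
We write $r(x)=\Dist(O,x)$, $B(R)=\{r\le R\}$ and $S(R)=\{r=R\}$, and $V(R)$ for the volume of $B(R)$. The sphere at infinity $\partial M$ is identified with the unit sphere in $T_OM$. For $x,y\in (M\cup\partial M)\setminus\{O\}$, the angle which they subtend at $O$ is $\angle(x,y)$. The \emph{truncated cones} about $x$ are the sets
\[ \Gamma(x,\eta,R)=\{z\in M: r(z)>R,\ \angle(x,z)<\eta\}. \]
Convergence to $\xi\in\partial M$ means eventually lying in each truncated cone about $\xi$. The smallest convex set containing $A$ is $\conv(A)$. Primes on a function on a manifold denote derivatives along a unit speed geodesic. The letters $c,C$ denote positive constants which may change from line to line.
\end{notation}

Our main results concern the following two conditions.

\begin{assumption}\label{ass:curv}
$K\le-1$ everywhere.
\end{assumption}

\begin{assumption}\label{ass:vol}
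$\displaystyle\int^\infty e^{-r}\log\log V(r)\,dr<\infty$.
\end{assumption}

If $\Ric\ge-(d-1)e^{\Phi(r)}$ on $B(r)$, where $\Phi(r)\ge0$, then Bishop's comparison theorem gives, for large $r$,
\begin{equation}\label{eq:bishop}
\log\log V(r)\le \tfrac12\Phi(r)+\log r+C.
\end{equation}
Assumption \ref{ass:vol} therefore holds if $\int^\infty e^{-r}\Phi(r)\,dr<\infty$.

\begin{definition}
$M$ is \emph{convex at infinity} if, for every $\xi\in\partial M$ and every truncated cone $\Gamma$ about $\xi$, the set $\conv(M\setminus\Gamma)$ is disjoint from some truncated cone about $\xi$.
\end{definition}

\begin{theorem}\label{thm:hull}
Under Assumptions \ref{ass:curv} and \ref{ass:vol} there are $R_0$ and a decreasing function $\omega$, with $\omega(R)\to0$ as $R\to\infty$, having the following property. If $A\subset M$, $x\in\conv(A)$ and $r(x)=R\ge R_0$, then some $a\in A$ satisfies
\[ r(a)>R-2\quad\text{and}\quad\angle(x,a)\le\omega(R). \]
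In particular, $M$ is convex at infinity.
\end{theorem}

We turn to processes. Brownian motion has generator $\frac12\Delta$. It may explode, and its limits are always taken as time increases to the lifetime. For a time-homogeneous Markov chain $(X_n)$ on $M$ started at $x$, we follow \cite{ak} in describing the increment by the vector $v=\exp_x^{-1}(X_1)$.

\begin{assumption}\label{ass:chain}
There are $p>2$, $C_p<\infty$ and $\epsilon>0$ such that, for all $x\in M$:
\begin{enumerate}[(i)]
\item $\E_x[|v|^p]\le C_p\,\E_x[|v|^2]<\infty$;
\item (zero drift) $\E_x[v]=0$;
\item (ellipticity) $\E_x[\langle v,w\rangle^2]\le(1-\epsilon)\E_x[|v|^2]$ for every unit vector $w\in T_xM$;
\item (non-confinement) $\limsup_n r(X_n)=\infty$, $\PP_x$-almost surely.
\end{enumerate}
\end{assumption}

This covers the uniformly elliptic zero-drift chains of \cite{ak}, but it also allows the steps to become arbitrarily short. An example is the \emph{spherical walk} with continuous step length $h:M\to(0,1]$, for which $v$ is uniform on the sphere of radius $h(x)$. It satisfies (iv) because $h$ is bounded below on balls and each step increases $r$ by at least $h/2$ with probability bounded below.

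\begin{theorem}\label{thm:limit}
Let $M$ satisfy Assumptions \ref{ass:curv} and \ref{ass:vol}, and let $X$ be Brownian motion or a chain satisfying Assumption \ref{ass:chain}. Then:
\begin{enumerate}[(i)]
\item $X$ converges almost surely to a point $X_\infty\in\partial M$;
\item for every continuous $f:\partial M\to\mathbb R$, the function $u(x)=\E_x[f(X_\infty)]$ is the unique bounded harmonic function such that $u(x)\to f(\xi)$ whenever $x\to\xi\in\partial M$.
\end{enumerate}
For a chain, harmonic means that $u$ is measurable and $u(x)=\E_x[u(X_1)]$.
\end{theorem}

Combined with the existence theorems of \cite{rt,chr}, Theorem \ref{thm:hull} also has nonlinear consequences, which we derive in the appendix.

\begin{corollary}\label{cor:nonlinear}
Under Assumptions \ref{ass:curv} and \ref{ass:vol}, the Dirichlet problems at infinity for the minimal graph equation and for the $p$-Laplacian, $p>1$, are uniquely solvable for all continuous data. Moreover, for $2\le k\le d-1$, every closed, topologically embedded $(k-1)$-dimensional submanifold of $\partial M$ is the asymptotic boundary of a complete area minimising locally rectifiable $k$-current modulo $2$.
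\end{corollary}

The next theorem says that neither the volume test nor the curvature test can be improved.

\begin{theorem}\label{thm:sharp}
Let $d\ge3$, and let $\Phi$ be a nondecreasing function such that $\Phi(r)/r\to\infty$ and $\int^\infty e^{-r}\Phi(r)\,dr=\infty$. There is a $d$-dimensional manifold $M$ satisfying Assumption \ref{ass:curv} such that:
\begin{enumerate}[(i)]
\item for all large $r$ we have $K\ge-e^{\Phi(r)}$ on $B(r)$, and $\log\log V(r)\le\Phi(r)$;
\item from every starting point, Brownian motion almost surely has no limit in $\partial M$, and the same holds for some spherical walk;
\item the Dirichlet problem at infinity for $\Delta$ is unsolvable for some continuous data, and $M$ is not convex at infinity.
\end{enumerate}
\end{theorem}

Together with \eqref{eq:bishop}, these theorems give the test announced in the introduction.

\begin{corollary}\label{cor:test}
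Let $d\ge3$, and let $\Phi$ be nondecreasing with $\Phi(r)/r\to\infty$. Consider the $d$-dimensional manifolds $M$ with $K\le-1$ everywhere and $K\ge-e^{\Phi(r)}$ outside a compact set. The Dirichlet problem at infinity is solvable on all of them if and only if
\[ \int^\infty e^{-r}\Phi(r)\,dr<\infty. \]
The same equivalence holds for convexity at infinity, and for almost sure convergence of Brownian motion to a point of $\partial M$.
\end{corollary}

\section{Geometric Estimates and Proof of Theorem \ref{thm:hull}}
\label{sec:geom}

Our strategy is to show that a convex hull cannot have a narrow peak away from the set that generates it. We first construct a function which detects such peaks. This step uses only $K\le0$.

\begin{lemma}\label{lem:soft}
Let $r(x)=R>\rho>0$, let $\beta,L>0$ and let $0<\delta<\pi$. Suppose that
\begin{equation}\label{eq:far}
\Dist(x,y)\ge R-\rho+L\quad\text{for all }y\in S(\rho)\text{ with }\angle(x,y)=\delta.
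\end{equation}
There are points $y_1,\dots,y_N\in S(\rho)$, where $N\le c_dV(\rho+1)$ and $c_d$ depends only on $d$, such that the functions
\[ f_0=r+L,\qquad f_j=\rho+\Dist(\cdot,y_j),\qquad F=-\frac1\beta\log\sum_{j=0}^Ne^{-\beta f_j} \]
have the following properties.
\begin{enumerate}[(i)]
\item $F(x)\ge R+L-\beta^{-1}\log(N+1)$.
\item $F\le r+L$ everywhere.
\item $F(z)\le r(z)+1$ if $r(z)\ge\rho$ and $\angle(x,z)=\delta$.
\item Outside $B(\rho)$, with the probability weights $p_j=e^{\beta(F-f_j)}$,
\[ F''=\sum_jp_jf_j''-\beta Q,\qquad Q:=\sum_jp_j(f_j')^2-(F')^2\le\max_j|\nabla f_j-\nabla r|^2. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Take the $y_j$ to be a maximal subset of $\{y\in S(\rho):\angle(x,y)=\delta\}$ with mutual distances at least $1$. The open balls of radius $1/2$ about these points are disjoint, lie in $B(\rho+1)$, and have at least Euclidean volume. This bounds $N$.

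We have
\[ \min_jf_j-\beta^{-1}\log(N+1)\le F\le\min_jf_j, \]
which gives (ii) and, with \eqref{eq:far}, gives (i). In (iii), the segment from $O$ to $z$ meets $S(\rho)$ within distance $1$ of some $y_j$, so $f_j(z)\le r(z)+1$. For (iv), differentiation gives $F'=\sum p_jf_j'$ and $p_j'=-\beta p_j(f_j'-F')$, whence the formula. Since $Q$ is the variance of the numbers $f_j'$, it is at most $\sum p_j(f_j'-r')^2$.
\end{proof}

For the rest of this section Assumption \ref{ass:curv} is in force.

\begin{lemma}\label{lem:angles}
Let $y\in S(\rho)$ and $r(z)>\rho\ge5$.
\begin{enumerate}[(i)]
\item At $z$ we have $|\nabla\Dist(\cdot,y)-\nabla r|^2\le2e^{2(\rho-r(z))}$.
\item If $\Dist(z,y)\le r(z)-\rho+4$, then $\angle(z,y)<3e^{4-\rho}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The angle between the two gradients is the angle at $z$ of the triangle $Ozy$. It is at most the corresponding angle $\gamma$ of the comparison triangle in $\HH^2$. The side opposite $\gamma$ is not the longest, so $\gamma$ is acute. The sine rule gives $\sin\gamma\le\sinh\rho/\sinh r(z)\le e^{\rho-r(z)}$. Finally, $2(1-\cos\gamma)\le2\sin^2\gamma$.

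(ii) At time $t$ on the unit speed segment from $z$ to $y$ we have $r\ge r(z)-t\ge\rho-4$. By Rauch's theorem, the direction seen from $O$ moves at speed at most $1/\sinh r$. Hence $\angle(z,y)\le\int_{\rho-4}^\infty dt/\sinh t<3e^{4-\rho}$.
\end{proof}

For $\rho\ge6$ define
\[ \beta(\rho)=\log\big(1+c_dV(\rho+1)\big),\qquad T(\rho)=\rho+2+\tfrac12\log\big(2+2\beta(\rho)\big). \]
The function $T$ is continuous and strictly increasing. For $R\ge R_0:=T(6)$ put
\[ \delta(R)=3\exp\big(4-T^{-1}(R)\big), \]
and for a point $x$ with $r(x)=R\ge R_0$ put $U(x)=\Gamma(x,\delta(R),R-2)$.

\begin{proposition}\label{prop:peak}
Let $A$ be finite, let $H$ be the closure of $\conv(A)$, and let $x\in H$ have $r(x)=R\ge R_0$. If $A\cap U(x)=\emptyset$, then there is $z\in H$ with
\[ r(z)\ge R+2\quad\text{and}\quad\angle(x,z)=\delta(R). \]
\end{proposition}

\begin{proof}
Write $U=U(x)$. Apply Lemma \ref{lem:soft} with $\rho=T^{-1}(R)$, $\beta=\beta(\rho)$, $\delta=\delta(R)$ and $L=4$. Condition \eqref{eq:far} holds by Lemma \ref{lem:angles}(ii), and we obtain $F(x)\ge R+3$.

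Hessian comparison gives $f_j''\ge1-(f_j')^2$. By Lemmas \ref{lem:soft}(iv) and \ref{lem:angles}(i), on $U$ we have
\[ F''+(F')^2\ge1-(1+\beta)Q\ge1-2(1+\beta)e^{2(\rho-R+2)}=0, \]
the last equality being the definition of $T$. Thus $e^F$ is convex along geodesics in $U$.

We claim that $F(z)\ge F(x)$ for some $z\in H\cap\partial U$. Suppose not. The set $H$ is convex, and it is compact because it lies in a ball. So there is $m<F(x)$ with $F\le m$ on $H\cap\partial U$. Consider the closed set
\[ H'=H\setminus\{z\in U:F(z)>m\}, \]
which contains $A$. A geodesic segment with endpoints in $H'$ lies in $H$. Each end of a component of its intersection with $U$ belongs to $H\cap\partial U$ or to $H'\cap U$, so $F\le m$ there. By convexity of $e^F$, we have $F\le m$ on the whole component. Hence $H'$ is convex, and so $H'=H$. This is absurd because $x\notin H'$, and the claim follows.

The point $z$ cannot have $r(z)=R-2$, since then $F(z)\le R+2$ by Lemma \ref{lem:soft}(ii). So $\angle(x,z)=\delta$, and Lemma \ref{lem:soft}(iii) gives $r(z)\ge F(z)-1\ge R+2$.
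\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hull}]
Since $T(\rho)=\rho+\frac12\log\log V(\rho+1)+O(1)$, Fubini's theorem and Assumption \ref{ass:vol} give
\[ \int_{R_0}^\infty e^{-T^{-1}(R)}\,dR=\int_6^\infty e^{-\rho}\big(T(\rho)-R_0\big)\,d\rho<\infty. \]
Thus $\delta$ is decreasing and integrable, so $\omega(R):=\sum_{k\ge0}\delta(R+2k)$ is finite and decreases to $0$.

Let $x\in\conv(A)$ with $r(x)=R\ge R_0$. We may take $A$ finite, because the union of the hulls of the finite subsets of $A$ is convex. Let $H$ be as in Proposition \ref{prop:peak}, and suppose that no point $a$ as in the theorem exists. We construct points $x_k\in H$, starting from $x_0=x$, with
\[ r(x_k)\ge R+2k,\qquad\angle(x,x_k)\le\sum_{j<k}\delta(R+2j). \]
Given $x_k$, the set $U(x_k)$ lies in $\Gamma(x,\omega(R),R-2)$ and so misses $A$. Proposition \ref{prop:peak} then supplies $x_{k+1}$. The sequence contradicts the compactness of $H$.

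Finally, let $A=M\setminus\Gamma(\xi,\eta,R)$. If $R'\ge\max(R_0,R+2)$ and $\omega(R')\le\eta/2$, then what we have proved shows that $\conv(A)$ misses $\Gamma(\xi,\eta/2,R')$.
\end{proof}

\section{Limiting Directions and Proof of Theorem \ref{thm:limit}}
\label{sec:limits}

In this section $M$ satisfies Assumption \ref{ass:curv}, and $X$ is Brownian motion or a chain satisfying Assumption \ref{ass:chain}. We show that convex sets repel $X$. The following comparison result is standard, and a proof is included in the appendix.

\begin{lemma}\label{lem:dist}
Let $H$ be a nonempty closed convex set. Then $D=\Dist(\cdot,H)$ is convex. On $M\setminus H$ it is locally $C^{1,1}$, with $|\nabla D|=1$, and almost everywhere on each geodesic in $M\setminus H$,
\[ D''\ge\big(1-(D')^2\big)\tanh D. \]
\end{lemma}

\begin{proposition}\label{prop:repel}
There is a constant $D_0$ such that, for $H$ and $D$ as above and all $x\in M$,
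\[ \PP_x[X\text{ ever visits }H]\le\frac{1+D_0}{1+D(x)}. \]
\end{proposition}

\begin{proof}
It suffices to show that $(1+D(X))^{-1}$, stopped on entering $\{D\le D_0\}$, is a supermartingale. For Brownian motion, $\Delta D\ge\tanh D$ weakly outside $H$, so $(1+D)^{-1}$ is superharmonic on $\{D>2\}$.

For a chain, suppose that $D(x)\ge2$ and $v\ne0$. Let $q(t)$ be the right derivative of $D(\exp_x(tv/|v|))$. This is nondecreasing, with values in $[-1,1]$. On $[0,1]$, Lemma \ref{lem:dist} gives
\[ q'\ge\tfrac12(1-q^2)\ge\tfrac12(1-q(0)^2)-(q-q(0)), \]
and therefore $q(t)-q(0)\ge\frac14(1-q(0)^2)t$ there. Put $w=\nabla D(x)$ and $Y=D(X_1)-D(x)$. Integrating, we find that for every $\Lambda\ge1$,
\[ Y\ge\langle v,w\rangle+\tfrac18(1-q(0)^2)\min(|v|,1)^2\ge\langle v,w\rangle+\frac{|v|^2-\langle v,w\rangle^2}{8\Lambda^2}\,1_{|v|\le\Lambda}. \]
Write $m_2=\E_x[|v|^2]$, and fix $\Lambda$ with $C_p\Lambda^{2-p}\le\epsilon/2$. Then $\E_x[|v|^21_{|v|>\Lambda}]\le\epsilon m_2/2$, so zero drift and ellipticity give $\E_x[Y]\ge\epsilon m_2/(16\Lambda^2)$.

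Let $b=1+D(x)$. We have $b+Y\ge1$, $|Y|\le|v|$ and
\[ \frac1{b+Y}-\frac1b=\frac1{b^2}\left(-Y+\frac{Y^2}{b+Y}\right). \]
Splitting according to whether $|v|\le b/2$, we obtain
\[ \E_x\left[\frac{Y^2}{b+Y}\right]\le\left(\frac2b+C_p\Big(\frac2b\Big)^{p-2}\right)m_2. \]
This is at most $\E_x[Y]$ once $b$ exceeds a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
We use Assumption \ref{ass:vol} only through convexity at infinity. Let $\Gamma$ be a truncated cone about $\xi\in\partial M$, and let $H$ be the closure of $\conv(M\setminus\Gamma)$. Then $H$ misses a truncated cone about $\xi$. A ball of fixed radius about $x$ subtends an angle at $O$ which tends to $0$ as $r(x)\to\infty$, so $\Dist(x,H)\to\infty$ as $x\to\xi$. By Proposition \ref{prop:repel}, $\PP_x[X\text{ ever leaves }\Gamma]\to0$ as $x\to\xi$. Since $\partial M$ is compact, it follows that for all $\eta,R>0$,
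\begin{equation}\label{eq:key}
\PP_x[X\text{ ever leaves }\Gamma(x,\eta,R)]\to0\quad\text{as }r(x)\to\infty.
\end{equation}

The process leaves every ball almost surely. Apply the strong Markov property at the exit times of larger and larger balls. By \eqref{eq:key}, for each $\eta$ and $R$ the path almost surely remains, from some time on, in a single set $\Gamma(z,\eta,R)$. This proves (i).

In (ii), $u$ is harmonic by the strong Markov property, and has the stated boundary values by \eqref{eq:key}. If $\tilde u$ is another solution, then $\tilde u(X)$ is a bounded martingale with limit $f(X_\infty)$, so $\tilde u=u$.
\end{proof}

\section{Generalising to Quadratically Decaying Curvature}
\label{sec:decay}

Lemma \ref{lem:soft} also applies under the weaker upper bound considered by Greene and Wu.

\begin{theorem}\label{thm:decay}
Suppose that $K\le-\alpha(\alpha-1)/r^2$ outside a compact set, where $\alpha>1$, and that
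\[ \log V(r)=O(r^\gamma)\quad\text{for some }0<\gamma<(\alpha-1)(2\alpha-1). \]
Then the conclusions of Theorem \ref{thm:limit} hold for Brownian motion.
\end{theorem}

In particular, a bound $\Ric\ge-Cr^{2b}$ for large $r$, with $b\ge0$, suffices if $b+1<(\alpha-1)(2\alpha-1)$. The corresponding condition in \cite{hsu} is $b+1<\alpha-1$. We do not claim that the exponent in Theorem \ref{thm:decay} is optimal.

\begin{proof}
For large $r$, the comparison Jacobi field is a combination of $r^\alpha$ and $r^{1-\alpha}$ in which $r^\alpha$ has a positive coefficient. After decreasing $\alpha$ slightly, we may therefore assume that for large $r$
\[ r''\ge\frac\alpha r\big(1-(r')^2\big), \]
and that the direction of a unit speed curve, seen from $O$, moves at speed at most $r^{-\alpha}$. The hypothesis on $\gamma$ allows us to choose $\kappa$ with
\[ \frac1\alpha<\kappa<\frac{2\alpha-1}{2\alpha-1+\gamma}. \]

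Let $R=r(x)$ be large, and put
\[ \rho=R^\kappa,\qquad L=\frac\rho2,\qquad\delta(x)=\int_{\rho/2}^\infty t^{-\alpha}\,dt,\qquad\beta=\frac{10}\rho\log\big(1+c_dV(\rho+1)\big). \]
The proof of Lemma \ref{lem:angles}(ii) shows that \eqref{eq:far} holds. Let $F$ be given by Lemma \ref{lem:soft}. Along a geodesic from $y_j$, after its last visit to $B(\rho)$, we have $r'\ge0$, and so $r^{2\alpha}(1-(r')^2)$ is nonincreasing. Hence $|\nabla f_j-\nabla r|^2\le2(\rho/r)^{2\alpha}$. On the set
\[ U=\{z:R/2<r(z)<2R,\ \angle(x,z)<\delta(x)\} \]
we have $\Delta f_j\ge1/(3R)$, because $K\le0$. As $\beta=O(\rho^{\gamma-1})$, the upper bound on $\kappa$ gives, for large $R$,
\[ \Delta F\ge\frac1{3R}-2d\beta\Big(\frac{2\rho}R\Big)^{2\alpha}\ge0\quad\text{on }U. \]

Let $\tau$ be the exit time of $U$, and let $a=\E_x[r(X_\tau)]-R$. We claim that $a\ge\rho/10$. Put $q=\PP_x[\angle(x,X_\tau)=\delta(x)]$. The inequality $F(x)\le\E_x[F(X_\tau)]$ and Lemma \ref{lem:soft}(i)--(iii) give
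\[ a\ge q(\rho/2-1)-\rho/10, \]
which proves the claim if $q\ge1/2$. Otherwise, write $r(X_t)=R+W_t+A_t$, where $W$ is a real Brownian motion and $A_t=\frac12\int_0^t\Delta r(X_s)\,ds$. Then $\E_x[A_\tau]=a$ and $A_\tau\ge\tau/(4R)$, so $\E_x[W_\tau^2]\le4Ra$. An exit through $S(R/2)$ or $S(2R)$ requires $|W_\tau|\ge R/4$ or $A_\tau\ge R/4$. By Markov's inequality $1/2\le68a/R$, which again proves the claim for large $R$.

Now let $\Psi=r^{1-\kappa\alpha}$, which tends to $0$ at infinity. Since $\Delta r\ge\alpha/r$ for large $r$, we have there
\[ \Delta\Psi\le-(\kappa\alpha-1)(1-\kappa)\,r^{-\kappa\alpha}\Delta r. \]
Consequently there is $R_1$ such that $\Psi$ is superharmonic outside $B(R_1)$ and, for $r(x)\ge R_1$,
\begin{equation}\label{eq:cost}
\Psi(x)-\E_x[\Psi(X_\tau)]\ge cR^{-\kappa\alpha}a\ge c\rho^{1-\alpha}\ge c\,\delta(x).
\end{equation}

Repeat the construction from $X_\tau$ to obtain stopping times $0=\tau_0<\tau_1<\cdots$, continuing as long as $r(X_{\tau_k})\ge R_1$. Summing \eqref{eq:cost} over these steps gives $\E_x[\sum_k\delta(X_{\tau_k})]\le C\Psi(x)$. If $X$ never enters $B(R_1)$, then by continuity the $\tau_k$ increase to the lifetime, so this sum bounds $\sup_t\angle(x,X_t)$. For $R'\ge R_1$ and $r(x)>R'$ it follows that
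\[ \PP_x[X\text{ ever leaves }\Gamma(x,\eta,R')]\le\left((R')^{\kappa\alpha-1}+C/\eta\right)\Psi(x). \]
This proves \eqref{eq:key}, and the rest of the proof of Theorem \ref{thm:limit} applies unchanged.
\end{proof}

\section{Examples}
\label{sec:examples}

In this section we prove Theorem \ref{thm:sharp}. Put $m=d-2$, and read $\HH^1$ as $\mathbb R$. Let $(\rho,\theta)$ be polar coordinates on $\HH^2$, and let $z=\tanh\rho\,(\cos\theta,\sin\theta)$ be the corresponding point of the Klein disc. Our manifold is
\[ M=\HH^2\times\HH^m\quad\text{with metric}\quad g_{\HH^2}+G^2g_{\HH^m},\qquad G=\psi(z)\cosh\rho, \]
where $\psi\ge1$ is a smooth convex function on the disc, equal to $1$ near the centre. The choice $\psi\equiv1$ would give $\HH^d$. We write $y$ for the coordinate in $\HH^m$ and $|y|$ for its distance from a base point, and take $O$ to be the point with $\rho=|y|=0$. Then $\rho\le r\le\rho+|y|$.

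By the warped product formulae \cite{bo}, $M$ is complete and its curvature operator is block diagonal. Its sectional curvatures lie between the least and the greatest of
\begin{equation}\label{eq:curv}
-1,\qquad\text{the eigenvalues of }-\frac{\Hess G}G,\qquad-\frac{1+|\nabla G|^2}{G^2}.
\end{equation}
Its Laplacian is
\begin{equation}\label{eq:lap}
\Delta=\Delta_{\HH^2}+m\langle\nabla\log G,\nabla\,\cdot\,\rangle+G^{-2}\Delta_{\HH^m}.
\end{equation}

We build $\psi$ from functions supported on small caps of the disc. The caps are indexed by a parameter $s$ and move round the boundary as $s$ increases, with rapidly increasing weights. The drift in \eqref{eq:lap} then pushes the process from each cap into the next.

Choose a smooth nondecreasing $\tilde\Phi$ with $\Phi(t-4)\le\tilde\Phi(t)\le\Phi(t-3)$. For large arguments define
\[ \Sigma(t)=100t+\frac{\tilde\Phi(t)}{100},\qquad a=\Sigma^{-1},\qquad\lambda(s)=e^{-a(s)}. \]
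Then $0<a'\le1/100$ and $a(s)\le s/100$. Integration by parts and the hypothesis on $\Phi$ give
\[ \int^\infty\lambda(s)\,ds=\int^\infty e^{-t}\Sigma'(t)\,dt=\infty. \]
We can therefore choose intervals $I_i=[s_i,t_i]$ for $i\ge1$, with $s_1$ large, such that
\[ \int_{I_i}\lambda(s)\,ds=1,\qquad a(s_{i+1})\ge5t_i+2. \]
Let $I=\bigcup_iI_i$. For $s\in I_i$ put $\varphi(s)=i+\int_{s_i}^s\lambda$, regarded as an angle. Fix a smooth $\chi:\mathbb R\to[0,1]$ supported in $[1,2]$ and equal to $1$ on $[5/4,7/4]$. Define
\begin{gather*}
W(s,\nu)=e^{11s}\chi(\nu),\qquad w=e^W-1,\\
\ell(z;s,\nu)=\tanh\rho\,\cos(\varphi(s)-\theta)-1+\nu\lambda(s)^2,\\
\psi(z)=1+\int_I\int_1^2w(s,\nu)\,\ell(z;s,\nu)_+\,d\nu\,ds.
\end{gather*}
Each $\ell$ is affine in $z$, so $\psi$ is convex. If $\ell>0$ then $2\lambda(s)^2>1-\tanh\rho\ge e^{-2\rho}$, and hence
\begin{equation}\label{eq:active}
a(s)<\rho+1.
\end{equation}
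So $\psi=1$ near the centre, and locally only a bounded range of $s$ contributes.

\begin{lemma}\label{lem:curv}
The function $\psi$ is smooth, and $M$ satisfies Assumption \ref{ass:curv} and Theorem \ref{thm:sharp}(i).
\end{lemma}

\begin{proof}
The inner integral is $\psi_s(u)$, where $u=\tanh\rho\cos(\varphi(s)-\theta)$ is linear in $z$ and, with $\nu_0=(1-u)/\lambda^2$,
\[ \psi_s(u)=\lambda^2\int_{\nu_0}^\infty w(s,\nu)(\nu-\nu_0)\,d\nu,\qquad\psi_s''(u)=\lambda^{-2}w(s,\nu_0). \]
This shows that $\psi$ is smooth.

In the hyperboloid model, $G$ is the restriction of $x_0\psi(x_1/x_0,x_2/x_0)$, which is homogeneous of degree one, and unit speed geodesics satisfy $x''=x$. Hence
\begin{equation}\label{eq:G}
G''=G+\cosh\rho\;D^2\psi(z',z'),
\end{equation}
where $D^2$ is the Euclidean Hessian and $|z'|\le1$. In particular $G''\ge G$. Next, put $G_1=G-\cosh\rho$. The quotient $G_1/\sinh\rho$ is an integral of the functions $(\cos(\varphi-\theta)-(1-\nu\lambda^2)\coth\rho)_+$ with nonnegative weights, so it is nondecreasing in $\rho$. Therefore
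\begin{equation}\label{eq:radial}
\partial_\rho G\ge\sinh\rho+G_1\coth\rho,
\end{equation}
and $1+|\nabla G|^2\ge(\cosh\rho+G_1)^2=G^2$. By \eqref{eq:curv}, $K\le-1$.

For the lower bound, note that $W(s,\cdot)$ varies by at most a constant on $[\nu_0,\nu_0+e^{-11s}]$. It follows that
\[ \psi_s(u)+1\ge\lambda^2\int_{\nu_0}^{\nu_0+e^{-11s}}e^{W(s,\nu)}(\nu-\nu_0)\,d\nu\ge c\lambda^4e^{-22s}\psi_s''(u)\ge ce^{-23s}\psi_s''(u). \]
Integrate over the range $s\le\Sigma(\rho+1)$ allowed by \eqref{eq:active} to obtain $\|D^2\psi\|\le Ce^{24\Sigma(\rho+1)}\psi$. By \eqref{eq:G}, we have $G''\le b^2G$ on $\{\rho\le r+1\}$, where $b^2=Ce^{24\Sigma(r+2)}\ge1$. Starting in $\{\rho\le r\}$, follow a geodesic in the direction of $-\nabla G$ for unit time. Comparison with the equation $f''=b^2f$ gives $0<G\cosh b-|\nabla G|\,b^{-1}\sinh b$, so $|\nabla G|\le2bG$. Thus $K\ge-5b^2$ on $B(r)$. Since
\[ 24\Sigma(r+2)\le2400(r+2)+\Phi(r)/4 \]
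and $\Phi(r)/r\to\infty$, we have $5b^2\le e^{\Phi(r)}$ for large $r$. The volume bound follows from \eqref{eq:bishop}.
\end{proof}

We now estimate the drift. Fix $i$. On the sector $i<\theta<i+1$, define $\sigma=\sigma(\theta)\in I_i$ by $\varphi(\sigma)=\theta$, and let
\begin{gather*}
F_1=5\rho-\sigma,\qquad F_2=5\sigma-\rho,\\
\Omega_i=\left\{i+\tfrac18\le\theta\le i+\tfrac78,\quad a(\sigma)+3\le\rho\le5\sigma\right\}\subset M.
\end{gather*}
We have $d\sigma/d\theta=1/\lambda(\sigma)$ and $d^2\sigma/d\theta^2=a'(\sigma)/\lambda(\sigma)^2$. Hence
\begin{equation}\label{eq:sigma}
|\nabla\sigma|\le1\quad\text{and}\quad|\Delta_{\HH^2}\sigma|\le1\qquad\text{where }\rho\ge a(\sigma)+3.
\end{equation}

\begin{proposition}\label{prop:drift}
For all large $i$, we have $\Delta e^{-F_k}<0$ on $\Omega_i$ for $k=1,2$.
\end{proposition}

\begin{proof}
Fix a point of $\Omega_i$. All estimates are uniform in this point as $i\to\infty$, and we may assume that $[\sigma,\sigma+3]\subset I_i$. Let $\mu$ be the measure $w1_{\ell>0}\,d\nu\,ds$ on $I\times[1,2]$, and let $Z$ be its total mass. Differentiating $\psi$ gives
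\begin{equation}\label{eq:grad}
\begin{split}
\cosh^2\rho\,\langle\nabla\psi,\nabla\rho\rangle&=\int\cos(\varphi(s)-\theta)\,d\mu,\\
\cosh^2\rho\,\langle\nabla\psi,\nabla\sigma\rangle&=\coth\rho\int\frac{\sin(\varphi(s)-\theta)}{\lambda(\sigma)}\,d\mu.
\end{split}
\end{equation}
Put $E=\exp(e^{11(\sigma+1/2)})$. We locate the mass of $\mu$ by three observations.

First, $\ell\le0$ for $s\ge\sigma+3$. For $s\in I_j$ with $j>i$, this follows from \eqref{eq:active}. For $s\in I_i$ we have $3\lambda(s)\le\varphi(s)-\theta\le1$, and so $1-\cos(\varphi(s)-\theta)>2\lambda(s)^2$.

Second, $w\le E$ for $s\le\sigma+\frac12$, so this range has mass at most $2\sigma E$.

Third, on $[\sigma+1,\sigma+1.1]\times[5/4,7/4]$ we have
\[ \ell\ge\nu\lambda(s)^2-(1-\tanh\rho)-\tfrac12(\varphi(s)-\theta)^2\ge\left(\tfrac54e^{-0.022}-2e^{-6}-0.605\right)\lambda(\sigma)^2>0. \]
On this rectangle $w\ge20E^2$, and therefore $Z\ge E^2$.

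Since $1/\lambda(\sigma)\le e^\sigma$, the range $s\le\sigma+\frac12$ contributes $o(Z)$ to both integrals in \eqref{eq:grad}. On the remaining range $\sigma+\frac12\le s\le\sigma+3$ we have $0.49\lambda(\sigma)\le\varphi(s)-\theta\le3\lambda(\sigma)$. So the first quantity in \eqref{eq:grad} lies in $[0.9Z,Z]$ and the second lies in $[0.4Z,4Z]$. It follows that
\begin{equation}\label{eq:push}
\cosh^2\rho\,\langle\nabla\psi,\nabla F_k\rangle\ge Z/2\qquad(k=1,2).
\end{equation}

Next we compare $\psi$ with $Z$. Since $\partial_sw=11We^W$, considering separately the cases $W\le e^{11\sigma}$ and $W>e^{11\sigma}$ shows that
\[ w\le E+\tfrac1{11}e^{-11\sigma}\partial_sw. \]
We have $\ell_+\le1$ and $|\partial_s\ell|\le1$, and $\ell_+$ vanishes at $s=\sigma+3$. Integrating by parts in $s$, and discarding a nonpositive boundary term, we get
\[ \int_1^2\int_{\sigma+1/2}^{\sigma+3}(\partial_sw)\,\ell_+\,ds\,d\nu\le Z. \]
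As $Z\ge E^2$, it follows that
\[ \psi\le1+2\sigma E+3E+\tfrac1{11}e^{-11\sigma}Z\le e^{-11\sigma}Z. \]
With \eqref{eq:push} and $\rho\le5\sigma$, this gives $\langle\nabla\log\psi,\nabla F_k\rangle\ge e^\sigma/2$. By \eqref{eq:lap},
\[ e^{F_k}\Delta e^{-F_k}=|\nabla F_k|^2-\Delta_{\HH^2}F_k-m\tanh\rho\;\partial_\rho F_k-m\langle\nabla\log\psi,\nabla F_k\rangle. \]
The first three terms are bounded independently of $i$, by \eqref{eq:sigma}. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Part (i) is Lemma \ref{lem:curv}. For (ii), consider the smooth positive functions
\[ \Psi_1=\frac1{\cosh\rho},\qquad\Psi_2=\log\cosh|y|+(m+1)\Psi_1. \]
By \eqref{eq:radial} we have $\partial_\rho\log G\ge\tanh\rho$, so \eqref{eq:lap} gives
\[ \Delta\Psi_1\le\Psi_1\left(\tanh^2\rho-\Psi_1^2-1-m\tanh^2\rho\right)\le-\Psi_1. \]
Also $\Delta\log\cosh|y|\le mG^{-2}\le m\Psi_1$, so $\Delta\Psi_2\le-\Psi_1$.

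For a spherical walk and a smooth function $f$, Taylor's theorem gives
\[ \E_x[f(X_1)]-f(x)=\frac{h(x)^2}{2d}\Delta f(x)+O(h(x)^3), \]
locally uniformly in $x$. The sets $\Omega_i$ are closed and form a locally finite family. We can therefore choose a continuous $h:M\to(0,1]$ so small that the left-hand side is negative everywhere for $f=\Psi_1,\Psi_2$, and negative on $\Omega_i$ for $f=e^{-F_1},e^{-F_2}$ and all large $i$. From now on $X$ is either this walk or Brownian motion.

The nonnegative supermartingales $\Psi_1(X)$ and $\Psi_2(X)$ converge. Hence $|y|$ is bounded along the path. Since $r\le\rho+|y|$ is unbounded along the path, $\Psi_1(X)\to0$. That is, $\rho(X)\to\infty$ almost surely.

Suppose that $X$ starts in
\[ L_i=\left\{i+\tfrac14\le\theta\le i+\tfrac12,\quad10\le\rho-a(\sigma)\le12\right\}\subset\Omega_i, \]
with $i$ large. Let $\hat\rho$ and $\hat\sigma$ be the increments of $\rho$ and $\sigma$ up to the exit from $\Omega_i$. The exit occurs because $\rho(X)\to\infty$. The exit point lies within distance $1$ of $\Omega_i$, so it is still in the sector. By optional stopping for $e^{-F_1}$ and $e^{-F_2}$, with probability at least $1-2e^{-2}>1/2$ we have
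\[ 5\hat\rho-\hat\sigma>-2\quad\text{and}\quad5\hat\sigma-\hat\rho>-2. \]
These inequalities imply $\hat\sigma>-\frac12$ and $(\hat\sigma-2)/5<\hat\rho<5\hat\sigma+2$. Since $a'\le1/100$ and $a(s)\le s/100$, the exit point then satisfies
\[ a(\sigma)+9<\rho<5\sigma\quad\text{and}\quad\theta>i+\tfrac18. \]
The only remaining way to leave $\Omega_i$ is through $\theta=i+\frac78$. Thus
\begin{equation}\label{eq:sweep}
\PP_x\left[\theta(X)\text{ ever leaves }[i+\tfrac14,i+\tfrac12]\right]\ge\tfrac12\qquad\text{for }x\in L_i.
\end{equation}

Now fix a starting point $x$ and a closed arc $J$ of length $1/8$. Let $\mathcal E$ be the event that $\theta(X)\in J$ at all times. The integers are dense modulo $2\pi$, so $J\subset[i+\frac14,i+\frac12]$ modulo $2\pi$ for infinitely many $i$. For such $i$, let $\mathcal E_i$ be the event that $X$ visits $L_i$ and that $\theta(X)\in J$ up to the first visit.

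If $i$ is large then $\mathcal E\subset\mathcal E_i$ almost surely. Indeed, on $\mathcal E$ the quantity $\rho-a(\sigma)$ starts negative and tends to infinity. By \eqref{eq:sigma}, a step of the walk which ends in $\{\rho-a(\sigma)\ge10\}$ changes it by at most $2$, so $L_i$ cannot be jumped over. The strong Markov property and \eqref{eq:sweep} now give $\PP_x[\mathcal E]\le\frac12\PP_x[\mathcal E_i]$. On the other hand, the sets $L_i$ recede to infinity, so $\limsup_i\mathcal E_i\subset\mathcal E$. By Fatou's lemma $\PP_x[\mathcal E]\le\frac12\PP_x[\mathcal E]$, and so $\PP_x[\mathcal E]=0$. Applying this at rational times and to a countable dense family of arcs, we conclude that $\theta(X)$ almost surely does not converge.

Suppose that a path converged to a point of $\partial M$. Then $r(X_t)+r(X_u)-\Dist(X_t,X_u)$ would tend to infinity as $t$ and $u$ approach the lifetime. The projection onto $\HH^2$ does not increase distances, and $r-\rho$ is bounded along the path. So the corresponding quantity for the projected path would also tend to infinity, which forces $\theta(X)$ to converge. This proves (ii).

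For (iii), suppose that each of the $d$ coordinate functions on $\partial M$ had a continuous harmonic extension. These bounded harmonic functions would converge along Brownian paths. As $r(X)\to\infty$, the direction of $X$ would converge, contrary to (ii). Finally, if $M$ were convex at infinity then the proof of Theorem \ref{thm:limit} would apply, again contradicting (ii).
\end{proof}

\appendix
\section{The Distance to a Convex Set}

\begin{proof}[Proof of Lemma \ref{lem:dist}]
Take a geodesic segment $[x_0,x_1]$, and let $z_0,z_1$ be the points of $H$ nearest to its ends. By Reshetnyak's majorisation theorem \cite{resh}, there is a $1$-Lipschitz map from a possibly degenerate convex quadrilateral in $\HH^2$ into $M$ which takes its sides isometrically onto those of $x_0x_1z_1z_0$. Let $\bar D$ be the distance in $\HH^2$ to the side corresponding to $[z_0,z_1]\subset H$. Then $D\le\bar D$ at corresponding points of $[x_0,x_1]$, with equality at the ends.

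In $\HH^2$, the hyperbolic sine of the signed distance to a line solves $f''=f$ along geodesics, and $\sinh\bar D$ is a supremum of such functions and $0$. It follows that on every segment $\sinh D$ lies below the solution of $f''=f$ with the same end values. That is, $(\sinh D)''\ge\sinh D$ in the sense of distributions. Since $\bar D$ is convex, the same comparison shows that $D$ is convex.

Outside $H$, the function $D$ is locally the minimum of a compact family of smooth distance functions, so it is also locally semiconcave. It is therefore locally $C^{1,1}$ there, with $|\nabla D|=1$. Expanding $(\sinh D)''$ gives the stated inequality.
\end{proof}

\section{Smooth Convex Sets and Nonlinear Problems}

The manifold $M$ satisfies the \emph{SC condition} of \cite{rt} if the following holds. For each $\xi\in\partial M$ and each open neighbourhood $\mathcal W\subset\partial M$ of $\xi$, there is an open set $\Omega\subset M$ with $C^2$ boundary and convex complement, such that the interior of the asymptotic boundary of $\Omega$ contains $\xi$ and lies in $\mathcal W$.

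Ripoll and Telichevesky \cite{rt} prove the first assertion of Corollary \ref{cor:nonlinear} under Assumption \ref{ass:curv} and the SC condition. Casteras, Holopainen and Ripoll \cite{chr} prove the second under the SC condition alone.

\begin{proof}[Proof of Corollary \ref{cor:nonlinear}]
We verify the SC condition. Choose a truncated cone $\Gamma$ about $\xi$ whose asymptotic boundary lies in $\mathcal W$. Let $H$ be the closure of $\conv(M\setminus\Gamma)$, and let $D=\Dist(\cdot,H)$. As in Section \ref{sec:limits}, $D(x)\to\infty$ as $x\to\xi$.

By Lemma \ref{lem:dist}, $(\cosh D)''\ge\sinh D\tanh D>0$ outside $H$. A continuous strictly convex function on a Riemannian manifold is a uniform limit of smooth strictly convex functions \cite{gwapprox}. So there is a smooth function $f$ on $M\setminus H$ with positive Hessian and $|f-\cosh D|<1/2$. Take a regular value $t\in(2,3)$ and put $\Omega=\{f>t\}$. Then $\Omega$ has smooth boundary, lies in $\Gamma$, and contains a truncated cone about $\xi$. The function $\max(f,t)$ equals $t$ near $H$, and so extends to a convex function on $M$. Hence $M\setminus\Omega$ is convex.
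\end{proof}

\end{document}
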